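# Measuring flatness of Boolean functions and the number of bent functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many Boolean functions of $m$ variables have a Walsh periodogram close to a prescribed one, where closeness is measured by an $L_2$-distance over the Fourier frequencies. At most $\exp(C2^m\eta\log^3(e/\eta))$ functions lie within distance $\varepsilon$ of any given periodogram, where $\eta=\max\{\varepsilon,2^{-\sqrt{m/(2\pi)}}\}$. In particular, the number of bent functions is $2^{o(2^m)}$. This disproves Tokareva's conjecture that every Boolean function of degree at most $m/2$ is a sum of two bent functions. Similar bounds follow for plateaued functions, for functions of maximal nonlinearity and for codes with small peak-to-average power ratio. The proof builds the distance into the quadratic form of a lattice. As a by-product we obtain a reverse Minkowski inequality whose bound per coordinate does not depend on the dimension.

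## 1 Introduction

Boolean functions with a flat Walsh spectrum are basic objects in cryptography, coding and design theory. They exist if the number $m$ of variables is even, and they are called bent [see Rothaus (1976)]. They are the functions farthest from all affine functions, and their supports are the Hadamard difference sets in $\mathbb F_2^m$. Their number $b_m$ is known only for $m\le8$ [see Langevin and Leander (2011)], and its growth is one of the central open questions of the subject.

The known constructions give lower bounds for $\log_2b_m$ of order $m2^{m/2}$ [see Potapov, Taranenko and Tarannikov (2024)]. For $m\ge4$ a bent function has algebraic degree at most $m/2$, which yields $\log_2b_m\le(\frac12+o(1))2^m$. Carlet and Klapper (2002) improved the terms of lower order. Potapov (2021) reduced the leading constant to $3/8$, and the best bound known to us is

$$\log_2b_m\le\Big(\frac{11}{32}+o(1)\Big)2^m \tag{1.1}$$

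[see Potapov (2024), who also treats plateaued functions]. Tokareva (2011) conjectured that every Boolean function of degree at most $m/2$ is the sum of two bent functions. This would imply $\log_2b_m\ge2^{m-2}$, which is compatible with (1.1). The question is therefore whether bent functions form a code of positive rate.

In the present paper we show that they do not. We prove

$$\log_2b_m\le Cm^{3/2}\,2^{m-\sqrt{m/(2\pi)}}, \tag{1.2}$$

so that the conjecture fails for all sufficiently large even $m$. The result is stable: the functions whose spectrum is flat up to an error $\varepsilon$ have a rate which tends to zero with $\varepsilon$. Moreover, the flat spectrum can be replaced by any other one. Arguments based on the algebraic degree do not apply to such approximate statements, and we know of no earlier bound for them with a rate tending to zero.

Our measure of flatness parallels one from time series analysis. Sen, Preuß and Dette (2013) express a structural hypothesis on a spectrum as the vanishing of an $L_2$-distance. They evaluate this distance by sums of the unsmoothed squared periodogram over the Fourier frequencies, and they show that such sums cannot be identified with the corresponding integrals. We measure flatness in the same way, and two features of the measure become important. First, the unsmoothed ordinates retain their arithmetic nature. Secondly, once the signs of the Walsh coefficients are recorded, the distance is controlled through a quadratic form which is a sum over frequencies. Counting functions at small distance thus becomes a problem about short vectors in a lattice. The densest part of this lattice is stationary, in the sense that it is invariant under time shifts, and so its determinant can be estimated one frequency at a time.

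The main tools come from the geometry of numbers. The reverse Minkowski theorem of Regev and Stephens-Davidowitz (2024) bounds the number of short vectors in a lattice without dense sublattices. It loses a power of the logarithm of the dimension, which is harmless for bent functions but too much for a fixed error $\varepsilon$. We therefore adapt their proof and remove this loss.

Section 2 introduces the measure of flatness, and Section 3 contains the main results. The lattice point inequality is stated in Section 4. All proofs are given in Sections 5 and 6.

## 2 Measuring flatness in the dyadic frequency domain

Throughout, $C$ and $c$ denote positive absolute constants which may change from line to line. Let $G=\mathbb F_2^m$ and $n=2^m$, where $m\ge1$. A Boolean function $f:G\to\mathbb F_2$ is identified with the sequence $x=(-1)^f\in\{\pm1\}^G$. For $x\in\mathbb R^G$ we define

$$(Wx)(\lambda)=\sum_{t\in G}(-1)^{\langle t,\lambda\rangle}x(t),\qquad \hat x=\frac{Wx}{\sqrt n},\qquad I_x(\lambda)=\hat x(\lambda)^2,$$

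and we call $I_x$ the periodogram of $x$. We have $W^2=n\,\mathrm{Id}$ and $\|\hat x\|=\|x\|$, where $\|\cdot\|$ is the Euclidean norm. Hence the periodogram of a Boolean function has mean $1$. The function is *bent* if $I_x\equiv1$, and *plateaued* if $I_x$ takes only one nonzero value.

The squared $L_2$-distance between $I_x$ and its best constant approximation is

$$D^2(x)=\frac1n\sum_{\lambda\in G}\big(I_x(\lambda)-1\big)^2=\frac1n\sum_{\lambda\in G}I_x(\lambda)^2-1. \tag{2.1}$$

It vanishes exactly for bent functions, and it is an affine function of the sum-of-squares indicator of Zhang and Zheng (1995). For an arbitrary spectrum $g:G\to[0,\infty)$ we compare amplitudes and put

$$\Delta^2(x,g)=\frac1n\sum_{\lambda\in G}\Big(\sqrt{I_x(\lambda)}-\sqrt{g(\lambda)}\Big)^2=\min_{y\in\{\pm1\}^G}\frac1n\,\big\|\hat x-\sqrt g\,y\big\|^2, \tag{2.2}$$

where products of functions are pointwise. Since $|\sqrt u-1|\le|u-1|$ for $u\geq 0$, we have

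$$\Delta(x,1)\le D(x). \tag{2.3}$$

The right-hand side of (2.2) suggests the following relaxation. For $a:G\to[0,\infty)$ and $\varepsilon\ge0$, let $\mathcal X(a,\varepsilon)$ be the set of all $x\in\mathbb Z^G$ with $\|x\|^2\le n$ for which there exists $y\in\mathbb Z^G$ such that

$$\|y\|^2\le n,\qquad\|\hat x-ay\|^2\le\varepsilon^2n. \tag{2.4}$$

Finally, let $B$ be binomially distributed with parameters $m$ and $1/2$. De Moivre's formula for the mean deviation and Stirling's formula give

$$\rho_m:=\mathbb E\Big|B-\frac m2\Big|=\frac m{2^m}\binom{m-1}{\lfloor(m-1)/2\rfloor}=\sqrt{\frac m{2\pi}}+O(m^{-1/2}). \tag{2.5}$$

Our bounds are expressed in terms of

$$R_m(\varepsilon)=\eta\log^3(e/\eta),\qquad\text{where }\ \eta=\max\{\varepsilon,2^{-\rho_m}\},\quad0\le\varepsilon\le1.$$

Note that $R_m(\varepsilon)\to0$ whenever $m\to\infty$ and $\varepsilon\to0$, and that $R_m(0)\le Cm^{3/2}2^{-\sqrt{m/(2\pi)}}$.

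## 3 The number of functions with a prescribed periodogram

**Theorem 3.1.** *For all $m\ge1$, $g:G\to[0,\infty)$ and $\varepsilon\in[0,1]$,*

$$\log\#\big\{x\in\{\pm1\}^G:\Delta(x,g)\le\varepsilon\big\}\le C\,2^mR_m(\varepsilon). \tag{3.1}$$

*In particular, the same bound holds for the Boolean functions with $D(x)\le\varepsilon$.*

Thus the periodogram determines a Boolean function up to $o(2^m)$ bits, even if it is known only up to an error $o(1)$. Theorem 3.1 is a special case of the next result.

**Theorem 3.2.** *For all $m\ge1$, $a:G\to[0,\infty)$ and $\varepsilon\in[0,1]$,*

$$\log\#\mathcal X(a,\varepsilon)\le C\,2^mR_m(\varepsilon).$$

The case $\varepsilon=0$ gives (1.2) and decides the conjecture described in the introduction.

**Corollary 3.3.** *The number of plateaued functions of $m$ variables, and in particular the number of bent functions, is at most*

$$\exp\Big(Cm^{3/2}\,2^{m-\sqrt{m/(2\pi)}}\Big).$$

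**Corollary 3.4.** *Let $m$ be even and $k\le c\,m^{-3/2}2^{\sqrt{m/(2\pi)}}$. Among the Boolean functions of degree at most $m/2$, the proportion of those which are sums of at most $k$ bent functions is at most $2^{-2^{m-2}}$. In particular, Tokareva's conjecture is false for all sufficiently large even $m$.*

The quantity $P(x)=\max_\lambda I_x(\lambda)$ is the peak-to-average power ratio of $x$ in multicode CDMA [see Paterson (2004)]. It also determines the nonlinearity of $x$, that is, its Hamming distance $\frac12(n-\sqrt{nP(x)})$ from the affine functions.

**Corollary 3.5.**

a) *Let $\varepsilon\in[0,1]$. A binary code of length $2^m$ whose words satisfy $P(x)\le1+\varepsilon^2$ has rate at most $CR_m(\varepsilon)$.*

b) *The number of Boolean functions of maximal nonlinearity is $2^{o(2^m)}$ as $m\to\infty$, for odd as well as for even $m$.*

**Remark 3.6.** The dependence on $\varepsilon$ in (3.1) cannot be better than polynomial. If $x'\in\{\pm1\}^G$ differs from $x$ in at most $\varepsilon^2n/4$ positions, then $\|\hat x-\hat x'\|^2\le\varepsilon^2n$ and hence $\Delta(x',I_x)\le\varepsilon$. For $g=I_x$, fixed $\varepsilon$ and large $m$, the left-hand side of (3.1) is therefore at least $cn\varepsilon^2\log(1/\varepsilon)$.

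The dependence on $m$ in Theorem 3.2 is optimal up to a factor $C\sqrt{\log m}$ in the exponent of the saving. Indeed, we show in Section 5.4 that for large even $m$

$$\log_2\#\mathcal X(1,0)\ge2^{m-2\sqrt{m\log m}-2}. \tag{3.2}$$

**Remark 3.7.** The true order of $\log b_m$ remains open, and by (3.2) a bound of the form $2^{(1-c)m}$ cannot follow from the relaxation (2.4) alone. We have not computed the constants, and Corollary 3.4 gives no explicit counterexample. For a cyclic group, (2.1) is, up to normalisation, the energy of the periodic model of Marinari, Parisi and Ritort (1994). Our method does not cover that case, because the Fourier coefficients there have continuous phases instead of signs.

## 4 Lattice points without a loss in the dimension

A lattice is a discrete subgroup of a Euclidean space, and a sublattice is any subgroup of it. The determinant of a lattice is its covolume in its own linear span, with $\det\{0\}=1$. We call a lattice *admissible* if all its sublattices have determinant at least $1$.

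**Theorem 4.1.** *There exists an absolute constant $\sigma_0\in(0,1)$ such that every admissible lattice $L$ of rank $N$ satisfies*

$$\sum_{w\in L}e^{-\|w\|^2/(2\sigma^2)}\le\exp\big(CNe^{-c\sigma^{-2/3}}\big),\qquad0<\sigma\le\sigma_0. \tag{4.1}$$

*Consequently, for $0<\delta\le1$,*

$$\#\{w\in L:\|w\|^2\le3\delta N\}\le\exp\big(CN\delta\log^3(e/\delta)\big). \tag{4.2}$$

The lattice $\mathbb Z^N$ shows that at most the power of the logarithm in (4.2) can be improved.

Regev and Stephens-Davidowitz (2024), answering a question of Dadush, proved that the sum in (4.1) is at most $3/2$ if $\sigma\le c/\log(N+1)$. Their theorem yields (4.2) with $\log^2(N+1)$ in place of $\log^3(e/\delta)$. This would suffice for Corollary 3.3 with $m^2$ in place of $m^{3/2}$, but it gives nothing in Theorem 3.1 for fixed $\varepsilon$.

The proof of Theorem 4.1 follows theirs, including the induction due to Shapira and Weiss (2016) and the use of the maximal Gaussian position of Bobkov (2011). The additional ingredient is Lemma 6.2.

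## 5 Appendix: technical details

We use two classical facts [see Stuhler (1976) and Grayson (1984)]. A lattice has only finitely many sublattices with determinant below a given bound. Any two sublattices $M,M'$ satisfy

$$\det(M+M')\,\det(M\cap M')\le\det M\,\det M'. \tag{5.1}$$

We now construct the lattice on which the proof of Theorem 3.2 rests. Fix $a:G\to[0,\infty)$ and a number $K$ with $1\le K\le2^{\rho_m/2}$, and let $S=\{\lambda:a(\lambda)>1/K\}$. For each frequency define a positive definite form on $\mathbb R^2$ by

$$q_\lambda(\xi,y)=\begin{cases}\dfrac{\xi^2}n+y^2+K^4\Big(\dfrac\xi{\sqrt n}-a(\lambda)y\Big)^2,&\lambda\in S,\\[3mm]K^2\Big(\dfrac{\xi^2}n+y^2\Big),&\lambda\notin S.\end{cases}$$

We equip $\mathbb R^G\times\mathbb R^G=(\mathbb R^2)^G$ with the squared norm

$$Q(\xi,y)=\sum_{\lambda\in G}q_\lambda\big(\xi(\lambda),y(\lambda)\big),$$

and we consider the lattice $\Lambda=W\mathbb Z^G\times\mathbb Z^G$ of rank $2n$.

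**Theorem 5.1.** *With respect to $Q$, every sublattice $M$ of $\Lambda$ satisfies $\det M\ge K^{\operatorname{rk}M}$.*

### 5.1 Proof of Theorem 5.1

*Step 1: reduction to a stationary sublattice.* Let $\mu$ be the minimum of $(\det M)^{1/\operatorname{rk}M}$ over the nonzero sublattices of $\Lambda$. We have to show $\mu\ge K$. Since $\operatorname{rk}(M+M')+\operatorname{rk}(M\cap M')=\operatorname{rk}M+\operatorname{rk}M'$, it follows from (5.1) that the sum of two minimisers is a minimiser.

For $t\in G$ let $\tau_t$ multiply the component at frequency $\lambda$ by $(-1)^{\langle t,\lambda\rangle}$. On $\xi=Wx$ this is the time shift $x\mapsto x(\cdot+t)$. Thus $\tau_t$ preserves both $\Lambda$ and $Q$. Adding all shifts of one minimiser, we obtain a minimiser $M$ which is invariant under every $\tau_t$. Let $E$ be its linear span. Minimality implies $M=\Lambda\cap E$.

The operator $n^{-1}\sum_t(-1)^{\langle t,\lambda\rangle}\tau_t$ is the projection onto the component at frequency $\lambda$, and it preserves $E$. Therefore

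$$E=\bigoplus_{\lambda\in G}E_\lambda,$$

where each $E_\lambda\subset\mathbb R^2$ is spanned by integer vectors.

*Step 2: a sum over the Fourier frequencies.* Put $M_\lambda=E_\lambda\cap\mathbb Z^2$, and let $d_\lambda$ be its determinant with respect to $q_\lambda$. The lattice $M^0=\bigoplus_\lambda M_\lambda$ has determinant $\prod_\lambda d_\lambda$. Because $\Lambda\subset(\mathbb Z^2)^G$, the lattice $M$ is the kernel of the homomorphism

$$M^0\to\mathcal A:=\mathbb Z^G/W\mathbb Z^G,\qquad(\xi,y)\mapsto\xi\bmod W\mathbb Z^G.$$

Let $\beta_\lambda\mathbb Z$, with $\beta_\lambda\ge0$, be the projection of $M_\lambda$ onto the first coordinate. The image of the homomorphism is generated by the elements $\beta_\lambda e_\lambda$, where $e_\lambda\in\mathcal A$ is the class of the $\lambda$-th unit vector.

Let $\nu(\lambda)$ be the largest $j\in\{0,\dots,m\}$ such that $2^j$ divides $\beta_\lambda$. Since $W^2=2^m\mathrm{Id}$, the group $\mathcal A$ is annihilated by $2^m$. Hence $\beta_\lambda e_\lambda$ and $2^{\nu(\lambda)}e_\lambda$ generate the same subgroup. With the notation

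$$h(u)=\mathbb E(B-u)_+,$$

Lemma 6.1 b) yields

$$\log_2\det M=\log_2\det M^0+\log_2[M^0:M]\ge\sum_{\lambda\in G}\big\{\log_2d_\lambda+h(\nu(\lambda))\big\}. \tag{5.2}$$

*Step 3: a single frequency.* We claim that for every $\lambda$

$$d_\lambda\,2^{h(\nu(\lambda))}\ge K^{\dim E_\lambda}. \tag{5.3}$$

Write $\nu=\nu(\lambda)$, and note that $h(\nu)\ge\max\{0,m/2-\nu\}$. The claim is clear if $E_\lambda=\{0\}$.

If $E_\lambda=\mathbb R^2$, then $\nu=0$ and $2^{h(0)}=\sqrt n$. The matrix of $q_\lambda$ has determinant $(1+K^4+K^4a(\lambda)^2)/n$ for $\lambda\in S$, and $K^4/n$ otherwise. In both cases $d_\lambda\ge K^2/\sqrt n$, as required.

If $E_\lambda$ is a line, then $M_\lambda$ has a generator $(\beta,y)$ with $\beta=\beta_\lambda$, and $d_\lambda^2=q_\lambda(\beta,y)$. There are three cases.

(i) Let $\beta=0$. Then $y=\pm1$. We have $d_\lambda\ge K^2a(\lambda)\ge K$ for $\lambda\in S$, and $d_\lambda=K$ otherwise.

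(ii) Let $\beta\ne0$, and suppose that $\lambda\notin S$ or $y=0$. Then $d_\lambda\ge K\beta/\sqrt n\ge K2^{\nu-m/2}$, and (5.3) follows from $h(\nu)\ge m/2-\nu$.

(iii) Let $\beta\ne0$, $y\ne0$ and $\lambda\in S$. Then $d_\lambda\ge\max\{\beta/\sqrt n,1\}\ge2^{(\nu-m/2)_+}$, and

$$(\nu-m/2)_++h(\nu)\ge\mathbb E(B-m/2)_+=\rho_m/2\ge\log_2K.$$

This proves (5.3). Together with (5.2) it gives $\det M\ge K^{\operatorname{rk}M}$, that is, $\mu\ge K$. $\Box$

### 5.2 Proof of Theorem 4.1

Let $\gamma_\sigma$ denote the centred Gaussian measure with covariance $\sigma^2\mathrm{Id}$ on the span of the lattice under consideration, and let $\varphi$ be its density. Fix $\sigma\le\sigma_0$ and $\kappa=C\exp(-c\sigma^{-2/3})$, with the constants of Lemma 6.2. Let $V(L)$ be the Voronoi cell of $L$, a symmetric convex body of volume $\det L$, and put $p(L)=\gamma_\sigma(V(L))$.

By the symmetry of $V(L)$, every $w\in L$ satisfies

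$$\gamma_\sigma(V(L)+w)=e^{-\|w\|^2/(2\sigma^2)}\int_{V(L)}\cosh\big(\langle z,w\rangle/\sigma^2\big)\,\gamma_\sigma(dz)\ge e^{-\|w\|^2/(2\sigma^2)}p(L).$$

Summing over $w$ shows that the left-hand side of (4.1) is at most $1/p(L)$. It therefore suffices to prove

$$p(L)\ge e^{-\kappa N} \tag{5.4}$$

for all admissible lattices of rank $N$. We use induction on $N$ and the identity

$$p(L)=\int_F\max_{w\in L}\varphi(z-w)\,dz\ \ge\ \gamma_\sigma(F), \tag{5.5}$$

which holds for every fundamental domain $F$ of $L$, because the integrand is $L$-periodic and equals $\varphi$ on $V(L)$.

*Step 1: split lattices.* Call an admissible lattice $L$ *split* if it has a sublattice $L'$ with $0<\operatorname{rk}L'<N$ and $\det L'=1$. There are no split lattices for $N=1$.

If $L$ is split, then $L'=L\cap\operatorname{span}L'$ by admissibility. Let $L''$ be the orthogonal projection of $L$ onto $(\operatorname{span}L')^\perp$. A sublattice of $L''$ has the same determinant as its preimage in $L$, so $L'$ and $L''$ are both admissible. The set $V(L')\times V(L'')$ is a fundamental domain of $L$ up to null sets. By (5.5) and the induction hypothesis,

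$$p(L)\ge p(L')\,p(L'')\ge e^{-\kappa N}.$$

*Step 2: reduction to a minimiser.* Shrinking a lattice decreases $p$. We may thus assume that some nonzero sublattice of $L$ has determinant $1$. Then either $L$ is split or $\det L=1$.

The admissible lattices of determinant $1$ in $\mathbb R^N$ form a closed set and contain no nonzero vector shorter than $1$. By Mahler's criterion this set is compact. For $A\in SL_N(\mathbb R)$, (5.5) gives

$$p(AL)=\int_{V(L)}\max_{w\in L}\varphi\big(A(z-w)\big)\,dz. \tag{5.6}$$

The integrand is locally Lipschitz in $A$, uniformly in $z$. Hence $p$ is continuous and attains its minimum over the compact set at some lattice $L_0$. It remains to prove (5.4) for $L_0$, and by Step 1 we may assume that $L_0$ is not split.

*Step 3: the position of the minimiser.* The determinants of the sublattices of $L_0$ with rank strictly between $0$ and $N$ are bounded away from $1$. So for each symmetric matrix $T$ with trace $0$, the lattice $e^{sT}L_0$ is admissible for small $|s|$. Therefore $s\mapsto p(e^{sT}L_0)$ has a local minimum at $s=0$.

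Put $V=V(L_0)$. If $z$ is an interior point of $V$ and $|s|$ is small, the maximum in (5.6) with $A=e^{sT}$ is attained at $w=0$. Dominated convergence shows that the following derivatives exist and agree:

$$0=\frac d{ds}\,p(e^{sT}L_0)\Big|_{s=0}=\frac d{ds}\int_V\varphi(e^{sT}z)\,dz\Big|_{s=0}=\frac d{ds}\,\gamma_\sigma(e^{sT}V)\Big|_{s=0}.$$

The (B)-theorem of Cordero-Erausquin, Fradelizi and Maurey (2004) states that $s\mapsto\gamma_\sigma(e^{sT}V)$ is log-concave for every symmetric convex body $V$ and every diagonal matrix $T$. By rotation invariance the same holds for symmetric $T$. It follows that $\gamma_\sigma(V)\ge\gamma_\sigma(e^TV)$.

By the polar decomposition, $\gamma_\sigma(V)\ge\gamma_\sigma(AV)$ for all $A\in SL_N(\mathbb R)$. As $V$ has volume $1$, Lemma 6.2 now gives (5.4), and (4.1) is proved.

Finally, (4.1) bounds the left-hand side of (4.2) by

$$\exp\Big(\frac{3\delta N}{2\sigma^2}+CNe^{-c\sigma^{-2/3}}\Big).$$

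Choose $\sigma^{-2/3}=C'\log(e/\delta)$, where the absolute constant $C'$ is so large that $cC'\ge1$ and $\sigma\le\sigma_0$. This yields (4.2). $\Box$

### 5.3 Proofs of the results in Section 3

**Proof of Theorem 3.2.** Let $\eta=\max\{\varepsilon,2^{-\rho_m}\}$ and $K=\eta^{-1/2}$. Then $1\le K\le2^{\rho_m/2}$ and $K^4\varepsilon^2\le1$.

For each $x\in\mathcal X(a,\varepsilon)$ choose $y$ as in (2.4), and put $r=\hat x-ay$. The map $x\mapsto(Wx,y\mathbf 1_S)\in\Lambda$ is injective. For $\lambda\notin S$ we have $Ka(\lambda)\le1$, and therefore

$$K^2\hat x(\lambda)^2\le2y(\lambda)^2+2K^2r(\lambda)^2.$$

Consequently,

$$Q(Wx,y\mathbf 1_S)\le\|\hat x\|^2+2\|y\|^2+2K^4\|r\|^2\le5n.$$

By Theorem 5.1 the lattice $K^{-1}\Lambda$ is admissible. It has rank $N=2n$, and the points just constructed give distinct vectors in it of squared norm at most $5n\eta\le3\eta N$. The assertion follows from (4.2) with $\delta=\eta$. $\Box$

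**Proof of Theorem 3.1.** By (2.2) the set in (3.1) is contained in $\mathcal X(\sqrt g,\varepsilon)$. The last statement follows from (2.3). $\Box$

**Proof of Corollary 3.3.** For a plateaued function we have $\hat x=ay$ with a constant $a>0$ and $y\in\{0,\pm1\}^G$, so that $x\in\mathcal X(a,0)$. The number $a\sqrt n$ is an integer between $1$ and $n$. We apply Theorem 3.2 to each of these $n$ values and use (2.5). The factor $n$ is absorbed by the constant in the exponent. $\Box$

**Proof of Corollary 3.4.** There are at least $2^{n/2}$ Boolean functions of degree at most $m/2$. The number of sums of at most $k$ bent functions is at most $(b_m+1)^k\le b_m^{2k}$. By Corollary 3.3 this is at most $2^{n/4}$ if $c$ is small enough. For large $m$ the value $k=2$ is allowed. $\Box$

**Proof of Corollary 3.5.** Since $I_x$ has mean $1$, (2.1) gives $D^2(x)\le P(x)-1$. Part a) therefore follows from Theorem 3.1. Schmidt (2019) proved that the minimum of $P(x)$ over $\{\pm1\}^G$ tends to $1$ as $m\to\infty$ through all integers. The functions of maximal nonlinearity are those which attain this minimum, so b) follows from a). $\Box$

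### 5.4 Proof of (3.2)

Let $i=\lceil2\sqrt{m\log m}\,\rceil$, $m'=m-i$, $n'=2^{m'}$ and $s=m/2-i$, where $m$ is even and so large that $s\ge0$. Let $W'$ and $B'$ be defined as $W$ and $B$, with $m'$ in place of $m$.

By Lemma 6.1 a), the lattice

$$L'=\{z\in\mathbb Z^{n'}:W'z\equiv0\bmod2^s\}$$

has index $2^{n'\mathbb E(s-B')_+}$ in $\mathbb Z^{n'}$. Since $s=\mathbb EB'-i/2$, Hoeffding's inequality gives

$$\mathbb E(s-B')_+\le me^{-i^2/(2m)}\le1/2.$$

Some coset of $L'$ thus contains at least $2^{n'/2}$ vectors with entries in $\{0,1\}$. Subtracting one of them from each, we obtain at least $2^{n'/2}$ elements of $L'$ with entries in $\{0,\pm1\}$.

Regard these as functions $x$ on $G$ which do not depend on the last $i$ variables. Then $Wx$ is divisible by $2^{i+s}=\sqrt n$. Hence $y=\hat x$ is an integer vector with $\|y\|^2=\|x\|^2\le n$, and $x\in\mathcal X(1,0)$. As $n'/2=2^{m-i-1}$, this proves (3.2). $\Box$

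## 6 Appendix: auxiliary lemmas

The first lemma compares a frequency-dependent family of generators with constant families. Part b) is proved by the standard uncrossing argument for submodular functions.

**Lemma 6.1.**

a) *The Smith normal form of $W$ has the diagonal entries $2^j$ with multiplicities $\binom mj$, $0\le j\le m$.*

b) *For $\nu:G\to\{0,\dots,m\}$ let $\mathcal A(\nu)$ be the subgroup of $\mathcal A=\mathbb Z^G/W\mathbb Z^G$ generated by the elements $2^{\nu(\lambda)}e_\lambda$, $\lambda\in G$. Then*

$$r(\nu):=\log_2|\mathcal A(\nu)|\ge\sum_{\lambda\in G}h(\nu(\lambda)),\qquad\text{where }h(u)=\mathbb E(B-u)_+.$$

**Proof.** a) The matrix $W$ is the $m$-th tensor power of $\begin{pmatrix}1&1\\1&-1\end{pmatrix}$, and this matrix is equivalent to $\operatorname{diag}(1,2)$ over $\mathbb Z$.

b) If $\nu\equiv u$ is constant, then $\mathcal A(\nu)=2^u\mathcal A$, and a) gives

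$$r(\nu)=\sum_{j=0}^m\binom mj(j-u)_+=nh(u). \tag{6.1}$$

Let $\wedge$ and $\vee$ denote the pointwise minimum and maximum. We have $\mathcal A(\nu\wedge\nu')=\mathcal A(\nu)+\mathcal A(\nu')$ and $\mathcal A(\nu\vee\nu')\subset\mathcal A(\nu)\cap\mathcal A(\nu')$. Hence

$$r(\nu\wedge\nu')+r(\nu\vee\nu')\le r(\nu)+r(\nu'). \tag{6.2}$$

A translation of the frequencies by $\omega\in G$ corresponds to multiplying $x(t)$ by $(-1)^{\langle t,\omega\rangle}$. It preserves $W\mathbb Z^G$ and so induces an automorphism of $\mathcal A$. Thus all $n$ translates $\nu(\cdot+\omega)$ have the same value of $r$.

Arrange these translates in a list. Apply a fixed sequence of comparisons which sorts every list of $n$ numbers, such as bubble sort, where each comparison replaces a pair $(\nu',\nu'')$ by $(\nu'\wedge\nu'',\nu'\vee\nu'')$. By (6.2) the sum of $r$ over the list never increases.

At each frequency the initial list is a permutation of $(\nu(\lambda))_{\lambda\in G}$. The final list therefore consists of the $n$ constant functions with these values. By (6.1),

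$$nr(\nu)\ge\sum_{\lambda\in G}nh(\nu(\lambda)).\qquad\Box$$

For the second lemma, let $Z$ be a standard Gaussian vector in $\mathbb R^N$. We write $\|\cdot\|_U$ for the norm with unit ball $U$, and $\mathcal N(U,U')$ for the number of translates of $U'$ needed to cover $U$. We need two results on origin-symmetric convex bodies $U\subset\mathbb R^N$.

(G1) If $\mathcal E\subset U\subset d\,\mathcal E$ for a centred ellipsoid $\mathcal E$, then there exists $A\in SL_N(\mathbb R)$ such that

$$\mathbb E\|Z\|_{AU}\le C\log(1+d)\operatorname{vol}(U)^{-1/N}.$$

This is the $\ell\ell^*$-estimate of Figiel, Tomczak-Jaegermann, Lewis and Pisier, combined with Urysohn's inequality [see Pisier (1989), Chapters 1–3].

(G2) There exists a centred ellipsoid $\mathcal E$ such that

$$\max\{\mathcal N(U,u\mathcal E),\ \mathcal N(\mathcal E,uU)\}\le e^{CN/u}\qquad\text{for all }u\ge1.$$

This is Pisier's regular version of Milman's ellipsoid [see Pisier (1989), Chapter 7].

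The auxiliary body in the next proof is of the type used in Milman's isomorphic symmetrization.

**Lemma 6.2.** *There exists an absolute constant $\sigma_0\in(0,1)$ with the following property. For every $N\geq 1$, every $\sigma\in(0,\sigma_0]$ and every origin-symmetric convex body $U\subset\mathbb R^N$ of volume $1$, there is a matrix $A\in SL_N(\mathbb R)$ such that*

$$\gamma_\sigma(AU)\ge\exp\big(-CNe^{-c\sigma^{-2/3}}\big).$$

**Proof.** Take $\mathcal E$ from (G2), and put

$$u=\exp(\sigma^{-2/3}),\qquad U_1=(U\cap\mathcal E)+u^{-1}\mathcal E.$$

Then $u^{-1}\mathcal E\subset U_1\subset2\mathcal E$. By the Brunn–Minkowski inequality, the volume of $U\cap(z+\mathcal E)$ is largest for $z=0$. Hence

$$\operatorname{vol}(U_1)\ge\operatorname{vol}(U\cap\mathcal E)\ge\frac1{\mathcal N(U,\mathcal E)}\ge e^{-CN}.$$

Applying (G1) to $U_1$, we find $A\in SL_N(\mathbb R)$ with

$$\ell:=\mathbb E\|Z\|_{AU_1}\le C\log(1+2u)\le C\sigma^{-2/3}.$$

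Each linear functional in the dual unit ball has Euclidean norm at most $\sqrt{\pi/2}\,\ell$, because its expected modulus at $Z$ is at most $\ell$. Thus $\|\cdot\|_{AU_1}$ is Lipschitz with this constant. For small $\sigma_0$ we have $\ell\le1/(4\sigma)$, and Gaussian concentration gives

$$1-\gamma_{2\sigma}(AU_1)=\mathbb P\Big(\|Z\|_{AU_1}>\frac1{2\sigma}\Big)\le\exp\Big(-\frac1{16\pi\sigma^2\ell^2}\Big)\le e^{-c\sigma^{-2/3}}\le\frac12. \tag{6.3}$$

On the other hand, $U_1\subset U+u^{-1}\mathcal E$, so (G2) implies

$$\mathcal N(AU_1,2AU)\le\mathcal N(\mathcal E,uU)\le e^{CN/u}.$$

By Anderson's inequality, no translate of $2AU$ has larger Gaussian measure than $2AU$ itself. Therefore

$$\gamma_{2\sigma}(AU_1)\le e^{CN/u}\,\gamma_{2\sigma}(2AU)=e^{CN/u}\,\gamma_\sigma(AU). \tag{6.4}$$

Combining (6.3) and (6.4), we obtain

$$-\log\gamma_\sigma(AU)\le CNe^{-\sigma^{-2/3}}+2e^{-c\sigma^{-2/3}},$$

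and the assertion follows. $\Box$
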